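# A proof of Abhyankar's inertia conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of characteristic $p>0$ and $G$ a finite group. Let $I=P\rtimes\langle c\rangle\le G$, where $P$ is a $p$-group and $c$ has order prime to $p$. We prove that $I$ is an inertia group at infinity of a connected étale $G$-cover of $\mathbb A^1_k$ whenever the conjugates of $P$ generate $G$. We also prove the analogue for several branch points.

## 1. Introduction

A finite group is *quasi-$p$* if it is generated by its $p$-elements. Raynaud [Ra] proved that these are exactly the Galois groups of connected étale covers of $\mathbb A^1_k$. An inertia group at infinity has the form $P\rtimes\langle c\rangle$. The conjugates of $P$ must generate the Galois group, because $\mathbb A^1_k$ has no nontrivial connected tame covers. Abhyankar's inertia conjecture ([Ab, §16], [HOPS, §4]) asserts that there is no other restriction.

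**Previous results.** Harbater [Ha] showed that the $p$-part of an inertia group can be enlarged, so Sylow $p$-subgroups always occur. The conjecture was proved for:

- $A_p$ and $\mathrm{PSL}_2(p)$ with $p\ge5$, by Bouw and Pries [BP];
- $A_{p+2}$ with $p\equiv2\pmod 3$ odd, by Muskat and Pries [MP];
- $A_{p+1}$ with $p\ge5$, and $A_{p+3},A_{p+4},A_{p+5}$ under congruence conditions on $p$, by Das [D1, D2];
- certain sporadic groups in particular characteristics, by Bisogno [Bi].

Obus [Ob] realized cyclic and dihedral inertia groups for $\mathrm{PSL}_2(\ell)$. The purely wild case $c=1$ was proved for products of alternating groups when $p$ is odd, and for some alternating and symmetric groups when $p=2$ [DK, D2]. To my knowledge, both the purely wild case for general $G$ and the full conjecture for $A_n$ were open.

**Theorem.** *Let $G$ be a finite group and let $x_1,\dots,x_r\in\mathbb P^1(k)$ be distinct, $r\ge1$. For each $i$ let $I_i=P_i\rtimes\langle c_i\rangle\le G$, where $P_i$ is a $p$-group and $c_i$ has order prime to $p$. Suppose the conjugates of $P_1,\dots,P_r$ generate $G$. Then there is a connected $G$-Galois cover of $\mathbb P^1_k$, étale outside the $x_i$, having $I_i$ as an inertia group above $x_i$ for every $i$.*

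The case $r=1$ is the inertia conjecture. The case $c_1=\dots=c_r=1$ is Das's generalized purely wild inertia conjecture [D1].

**Method.** Fejzullahu and Keating [FK] simplify Eisenstein polynomials by combining two principles. Small perturbations preserve what has already been arranged, and the leading effect of a perturbation is an additive polynomial, which can be used to cancel an unwanted term. Lemma 1 does something similar for covers of affinoids. It cancels all polar terms outside a prescribed subgroup and leaves the cover on the boundary unchanged.

We construct a cover with the desired branch points and one extra branch point, whose inertia lies in a Sylow subgroup $S$. The elements of $S$ that can be cancelled form a subgroup. We show that it contains the $P_i$, that it is strongly closed, and finally that it equals $S$.

Patching and semistable reduction are used in the manner of Raynaud, Harbater and Pop [Ra, Ha, Po]. Other inputs are Garuti's extension theorem, Scholze's tilting equivalence and Alperin's fusion theorem. The classification of finite simple groups enters only in §7, through the work of Flores and Foote.

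## 2. Conventions

Let $\mathbf C$ be the completed algebraic closure of $W(k)[1/p]$, and let $K$ be its tilt. Then $K$ is complete, algebraically closed, and of infinite transcendence degree over $k$. We work over $K$ unless stated otherwise. Discs and circles have radii in $|K^\times|$.

For a finite group $D$, a *$D$-cover* of a smooth algebraic or rigid curve is a smooth curve, finite over it, with a $D$-action making it a torsor outside finitely many points. **Covers need not be connected.** A *reduction* of a cover to $H\le D$ is an open and closed $H$-subcover from which it is induced. A *lift* of a $D/A$-cover $\bar Z$ is a $D$-cover $Z$ with an isomorphism $Z/A\cong\bar Z$.

We write $\langle R^D\rangle$ for the normal closure of $R$ in $D$, and $O^{p'}(D)$ for the subgroup generated by the $p$-elements.

**Pieces.** Take disjoint closed discs $\Delta_1,\dots,\Delta_n\subset\mathbb P^1$, $n\ge1$, and one residue class (a *hole*) in each. The complement $V$ of the holes is a *piece*. Its boundary $\partial V$ is the union of the circles $V\cap\Delta_i$, and its interior is $V^\circ=\mathbb P^1\setminus\bigcup\Delta_i$. Covers of pieces are always unbranched on the boundary.

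**Types.** Fix compatible primitive roots of unity $\zeta_m\in k$ for $p\nmid m$. Let $Q\le D$ be a $p$-group and let $c\in N_D(Q)$ have order $m$ prime to $p$. Consider a $D$-torsor on a circle, annulus or punctured disc centred at $a$. It has *type $(Q,c)$* if it has a reduction to $Q\langle c\rangle$ whose quotient by $Q$ is
$$z^m=x-a,\qquad c(z)=\zeta_m z .$$
At $\infty$ we use $z^m=x$. The inertia group need not be all of $Q\langle c\rangle$, and conjugate pairs define the same type.

Call $(Q,c)$ *realizable in $D$* if some $D$-cover of $\mathbb P^1$ is unbranched on $\mathbb A^1$ and has type $(Q,c)$ at $\infty$. Pulling back by $x\mapsto x^j$ with $p\nmid j$ shows that all pairs $(Q,c^j)$ are then realizable.

We use the following standard facts [FvdP, Ra, Se, HOPS].

**(F1)** Covers glue along finite affinoid coverings, and rigid covers of $\mathbb P^1$ are algebraic.

**(F2)** Over a sufficiently small disc around a point, a cover is a disjoint union of discs and is determined by its restriction to the punctured formal disc. Deleting a sufficiently small closed disc from the base does not disconnect a connected cover.

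**(F3)** By spreading out, a cover of $\mathbb P^1_K$ specializes to a cover of $\mathbb P^1_k$ with the same inertia groups and types. Connectedness is preserved, and branch points in $\mathbb P^1(k)$ stay fixed.

**(F4)** The groups $\pi_1(\mathbb A^1)$ and $\mathrm{Gal}(K((t)))$ are projective. Covers with group of order prime to $p$ are described by branch cycles, as in characteristic zero.

**(F5)** A quasi-$p$ group with Sylow subgroup $S$ has a connected cover unbranched on $\mathbb A^1$ and of type $(S,1)$ at $\infty$. This is Raynaud's theorem followed by a Kummer pullback.

## 3. Perturbing a cover

Part (a) of the next lemma is a Runge-type statement of a familiar kind. Part (b) is what allows us to shrink inertia groups.

**Lemma 1.** *Let $A\trianglelefteq D$ be a $p$-group and $\bar Z$ a $D/A$-cover of a piece $V$. Let $B\subset V^\circ$ be a finite set containing the branch points, and let $b\in B$. Suppose lifts of $\bar Z$ are given on $\partial V$ and on the punctured formal discs at the points of $B\setminus\{b\}$.*

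*(a) There is a lift $Z$ on $V$, unbranched outside $B$, inducing the given lifts.*

*(b) Suppose $\bar Z$ is connected over $V^\circ$ and unbranched at $b$, and let $\bar z$ lie above $b$. Let $R\trianglelefteq A$ satisfy $\langle R^D\rangle=A$. Then $Z$ can be chosen so that its inertia groups above $\bar z$ lie in $R$.*

*(c) If $\bar Z$ is connected over a nonempty open set $W\subset V^\circ$, then in (a) and (b) we may also require $Z$ to be connected over $W$.*

*Proof.* Choose the coordinate $x$ so that $\infty\notin V$. Then $\mathcal O(V)$ is a principal ideal domain, and covers unbranched outside $B$ correspond to torsors on the affine scheme $U=\operatorname{Spec}\mathcal O(V)\setminus B$. Write $K_\beta=K((x-\beta))$.

We prove (a) and (b) by induction on $|A|$, putting $R=A$ in case (a). Assume $A\ne1$. Choose $R_1\le R\cap Z(A)$ of order $p$ and put $M=\langle R_1^D\rangle$. This group is elementary abelian and central in $A$. By induction there is a $D/M$-cover $Z_1$ satisfying the conclusion for the images of our data.

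*Linearization.* Let $\mathcal M$ be the twist of $M$ by $Z_1$, or equivalently by $\bar Z$. Put $\mathcal E=\mathcal M\otimes_{\mathbb F_p}\mathcal O$ and $F=1\otimes\mathrm{Frob}$. For $X$ affine over $U$, the Artin–Schreier sequence gives
$$H^1(X,\mathcal M)=\mathcal E(X)/(1-F)\mathcal E(X),\qquad H^2(X,\mathcal M)=0 .$$
So $Z_1$ has a lift $Z_2$ to $D$, and its lifts over $X$ are the twists of $Z_2$ by $H^1(X,\mathcal M)$.

In case (b), the point $\bar z$ identifies $\mathcal M$ with $M$ at $b$. The local monodromy of $Z_1$ there takes values in $RM/M$, and by (F4) it lifts to $R$. We prescribe this lift at $b$. Its twists by $H^1(K_b,R_1)$ still have monodromy in $R$.

Thus we are given elements of $\mathcal E(\partial V)$ and of the $\mathcal E(K_\beta)$. We must find one element of $\mathcal E(U)$ congruent to them modulo the image of $1-F$. At $b$ there is no condition in case (a), and an error in $R_1\otimes K_b$ is allowed in case (b).

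*Stability.* Every sufficiently small $e$ lies in the image of $1-F$, since
$$e=(1-F)(e+Fe+F^2e+\cdots).$$
Choose a free $\mathcal O(V)$-lattice $\Lambda\subset\mathcal E(U)$ whose completions $\Lambda_\beta$, for $\beta\in B$, consist of such elements. By the Chinese remainder theorem we can meet the conditions at $B$ modulo the $\Lambda_\beta$.

We may then add any element of $\Lambda'$, where $\Lambda'=\Lambda[1/(x-b)]$ in case (a), and
$$\Lambda'=\{e\in\Lambda[1/(x-b)] : e\in R_1\otimes K_b+\Lambda_b\}$$
in case (b). It suffices to prove that $\Lambda'$ is dense in $\mathcal E(\partial V)$. In case (a) this is Runge's theorem, since poles are allowed at $b$ and in every hole.

*Density in case (b).* The Banach space $\mathcal E(\partial V)$ is of countable type. So it suffices to show that a continuous linear form $\lambda$ vanishing on $\Lambda'$ is zero. For $e\in\Lambda$ put
$$\psi(e)(w)=\lambda\!\left(\frac{e}{x-w}\right),\qquad w\in V^\circ .$$
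This is analytic in $w$, since $x-w$ is invertible on $\partial V\times V^\circ$. For $f\in\mathcal O(V)$ we have $(f-f(w))/(x-w)\in\mathcal O(V)$. As $\lambda$ kills $\Lambda$, it follows that $\psi(fe)=f\psi(e)$. Extend $\psi$ linearly to meromorphic and formal sections. Expanding at $w=b$ gives
$$\lambda(e)=\operatorname{Res}_b\psi(e)\,dx\qquad\text{for } e\in\Lambda[1/(x-b)]. \tag{1}$$

Every element of $R_1\otimes K_b$ is congruent modulo $\Lambda_b$ to an element of $\Lambda'$. Hence $\operatorname{Res}_b\, g\,\psi(u)\,dx=0$ for all $u\in R_1$ and $g\in K_b$. So $\psi(u)=0$ in $K_b$ for $u\in R_1$.

Pulled back to $\bar Z$, the map $\psi$ is a $D$-equivariant homomorphism from $M$ to the meromorphic functions on the connected curve $\bar Z|_{V^\circ}$. By the identity theorem at $\bar z$, its kernel contains $R_1$. The kernel is $D$-stable, so it is $M$. Therefore $\psi=0$, and (1) together with Runge's theorem gives $\lambda=0$.

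*Part (c).* Choose a small closed disc in $W\setminus B$ over which $\bar Z$ is trivial. On it take a lift induced from a connected $A$-torsor. Make a new hole in this disc, apply (a) or (b) with this additional boundary value, and glue the disc back. Over $W$, the stabilizer of a component of $Z$ then contains $A$ and surjects onto $D/A$. ∎

**Lemma 2.**

*(a) (Capping.) A cover of a closed disc in $\mathbb A^1$ whose boundary has type $(Q,c)$ extends to $\mathbb P^1$, with type $(Q,c)$ at $\infty$ and no other new branch point.*

*(b) (Grafting.) Let $Q\trianglelefteq D\le G$ with $Q$ a $p$-group. Let $X$ be a $D/Q$-cover of $\mathbb P^1$ of type $(1,\bar c_i)$ at distinct points $a_i\in\mathbb A^1$. Let $Y_i$ be $G$-covers of $\mathbb P^1$ of type $(Q,c_i)$ at $\infty$. Then there is a $G$-cover $Y$ of $\mathbb P^1$ with the following properties.*

- *Over a small disc around $a_i$, it is the restriction of $Y_i$ to an arbitrarily large disc, transported by an affine map sending $0$ to $a_i$.*
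- *Over the complementary piece $V$, it is induced from a lift $Z$ of $X$, branched only at $\infty$ and at branch points of $X$.*
- *If $X$ is connected, then $Z$ is connected over $V^\circ$.*

*(c) (Enlarging inertia; cf. [Ha].) A cover of type $(Q,c)$ at a point can be changed on an arbitrarily small disc around it, keeping the type and adding no other branch point, so that the inertia group becomes $Q\langle c\rangle$.*

In (b), wherever $X$ has type $(Q'/Q,\bar c')$ on $V$, the lift has type $(Q',c')$. If there are no points $a_i$, we graft a trivial cover at an unbranched point.

*Proof.* For (a), apply Lemma 1(a) to the Kummer cover of the outer disc.

For (b), the $Q\langle c_i\rangle$-reduction of $Y_i$ on a large circle induces, after rescaling, a lift of $X$ on a small circle around $a_i$. Apply Lemma 1(a),(c) with $b=\infty$ and arbitrary local lifts at the other branch points. Then glue.

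For (c), work with the $Q\langle c\rangle$-reduction on a small disc. By Lemma 1(a) we may divide by the Frattini subgroup $\Phi(Q)$, so assume $Q$ is elementary abelian. Let $z$ be a uniformizer of the Kummer cover that is an eigenvector for $c$, and let $(v_j)$ be an eigenbasis of $Q\otimes_{\mathbb F_p}K$. Choose distinct large integers $h_j$, prime to $p$, such that $e=\sum v_jz^{-h_j}$ is $c$-invariant.

Twist by $\varepsilon e$ with $\varepsilon\ne0$ small. The boundary torsor is unchanged. For each nonzero $\chi:Q\to\mathbb F_p$, the corresponding Artin–Schreier equation now has a pole of order prime to $p$. So the wild inertia group is $Q$. ∎

## 4. Filling a disc

**Lemma 3.** *Let $D$ be generated by a conjugation-invariant subset $\Sigma$. Every $D$-torsor on the circle $|x|=1$ extends to a $D$-cover of the disc $|x|\le1$ in which each inertia group lies in $\langle\sigma\rangle$ for some $\sigma\in\Sigma$.*

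*Proof.* The completed perfection of the unit disc over $K$ is the tilt of the limit of the unit discs over $\mathbf C$ under the $p$-th power map. Tilting identifies rational subsets and their finite étale covers, compatibly with restriction [Sc, Theorems 6.3 and 7.12]. Finite étale covers of a completed direct limit of affinoid algebras come from a finite level ([Sc, Lemma 7.5], [GR, 5.4.53]). In particular, completed perfection does not change finite étale covers.

Our torsor therefore corresponds to a torsor on the circle $|z|=1$ over $\mathbf C$, where $z$ is the coordinate at some finite level. That torsor is defined over a finite extension of $W(k)[1/p]$.

Garuti's theorem [Ga] says that a finite étale Galois cover of the unit circle over such a field extends, after a finite extension of the field, to a branched Galois cover of the unit disc with the same group. Apply it to a connected component of our torsor, and induce to $D$.

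Near a branch point the extension is a Kummer cover, with monodromy $g$, say. Write $g$ as a product of elements of $\Sigma$. Riemann's existence theorem gives a cover of $\mathbb P^1_{\mathbf C}$ with these elements as its branch cycles at finite points. On a large circle it is the same Kummer cover. Rescale it and glue it in place of a small disc around the branch point. We may thus assume that every inertia group is generated by an element of $\Sigma$.

Let $b_j$ be the branch points, so $|b_j|<1$. Choose $\varepsilon<1$ so small that the discs $|z-b_j|\le\varepsilon$ are disjoint and the cover on the $j$-th disc is induced from $\langle\sigma_j\rangle$, with $\sigma_j\in\Sigma$.

By the approximation lemma [Sc, Corollary 6.7(i)], there is a function $g_j$ on the tilt such that
$$\max(|z-b_j|,\varepsilon')=\max(|g_j|,\varepsilon')$$
at corresponding points, for a fixed $0<\varepsilon'<\varepsilon$. After approximating $g_j$ and raising it to a $p$-power, we may take $g_j\in K[x]$. The conditions $|z-b_j|\le\varepsilon$ and $|z-b_j|\ge\varepsilon$ then correspond to $|g_j|\le\delta_j$ and $|g_j|\ge\delta_j$, for a suitable $\delta_j$.

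Tilting back gives a $D$-torsor on
$$\{|x|\le1,\ |g_j|\ge\delta_j\text{ for all }j\}.$$
It extends the original torsor and is induced from $\langle\sigma_j\rangle$ on $\{|g_j|=\delta_j\}$.

The set $\{|g_j|\le\delta_j\}$ in the unit disc is a finite disjoint union of closed discs. The set $\{|g_j|=\delta_j\}$ is obtained from it by deleting finitely many residue classes. A cyclic torsor on the latter set is given by Kummer and Artin–Schreier–Witt equations, whose coefficients can be replaced by nearby rational functions. So it extends to a branched $\langle\sigma_j\rangle$-cover of these discs. Gluing proves the lemma. ∎

## 5. Connecting the wild branch points

We recall some consequences of semistable reduction for a $D$-cover of the Berkovich line [ABBR]. For a point $\eta$ of the cover, let $D_\eta$ be its stabilizer and $W_\eta\trianglelefteq D_\eta$ its wild inertia group. A point of the line is *wild* if $W_\eta\ne1$ for the points $\eta$ above it.

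If $\eta$ has type 2, then $D_\eta/W_\eta$ acts faithfully on the residue curve, and the quotient maps radicially onto the residue line. A point $e$ of the residue curve corresponds to a germ of annulus. Its stabilizer is $D_e=W_e\langle c\rangle$, with normal Sylow subgroup $W_e\supseteq W_\eta$, and the cover has type $(W_e,c)$ there for a suitable $c$.

The tree spanned by finitely many points of type 1 or 2 has a finite subdivision with the following property. Along each open edge of its preimage, $D_\eta$ and $W_\eta$ are constant, and they equal the groups $D_e,W_e$ of the germs at the ends.

**Lemma 4.** *Let $Y$ be a $D$-cover of $\mathbb P^1$ unbranched outside distinct points $b_1,\dots,b_n\in\mathbb A^1$, $n\ge2$. There is a $D$-cover $Y'$, unbranched outside points $b'_1,\dots,b'_n$, with the same types and inertia groups at corresponding points, such that:*

- *all distances $|b_i'-b_j'|$, $i\neq j$, have the same value $\rho$;*
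- *if $Y$ is wildly ramified at $b_i$, the whole segment from $b_i'$ to the Gauss point of the disc $|x-b_i'|\le\rho$ is wild.*

*Proof.* By (F3), assume $Y$ is defined over $k$. By Hensel's lemma, a torsor on a circle is isomorphic to all its sufficiently small translates. So we can cut out a small disc around each $b_i$, translate the cover on it by a small $\varepsilon_i$, and glue it back. Choose the $\varepsilon_i$ algebraically independent over $k$.

Next choose $b_i'$ algebraically independent over $k$, with all mutual distances equal to some $\rho<1$. Apply to the algebraic cover just constructed an abstract automorphism of $K/k$ sending $b_i+\varepsilon_i$ to $b_i'$. Call the result $Y'$. Its local torsor at $b_i'$, in the coordinate $t=x-b_i'$, is the local torsor of $Y$ at $b_i$, because the latter is defined over $k$.

We now use the concavity of the generic radius of convergence, as in the theory of $p$-adic differential equations. Choose a basis of the coordinate ring of $Y'$ over $K[x,1/\prod(x-b'_j)]$. Let $M_\nu$ be the matrix expressing the $\nu$-th Hasse derivatives of the basis in terms of the basis. With $|\cdot|_r$ the Gauss norm on $|t|=r$, put
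$$\varphi(s)=\limsup_{\nu\to\infty}\max\Bigl(0,\tfrac1\nu\log|t^\nu M_\nu|_{e^s}\Bigr),\qquad s\le\log\rho .$$
This function is convex, because the entries of $M_\nu$ are analytic on $0<|t|<\rho$.

By Taylor's formula, $re^{-\varphi(\log r)}$ is the largest radius, at most $r$, of an open disc around a generic point of $|t|=r$ over which the cover splits. If the corresponding type 2 point is not wild, the cover has generically étale reduction there. Hensel's lemma then gives $\varphi(\log r)=0$.

For $s\ll0$, (F2) allows us to compute $\varphi$ from $Y$. Its matrices can be taken with entries in $k(t)$, and $|f|_r=r^{\operatorname{ord}f}$ for $f\in k(t)$ and $r<1$. Hence $\varphi(s)=-\kappa s$ for $s\ll0$, with a constant $0\le\kappa<\infty$.

Suppose $Y$ is wildly ramified at $b_i$. A local branch is $t=y^mu(y)$ with $p\mid m$ and $u\in k[[y]]^\times$. This map has inseparable reduction on every small circle, so it does not split over a residue disc. Thus $\kappa>0$. Convexity now gives $\varphi(s)\ge-\kappa s>0$ for all $s\le\log\rho$. So all type 2 points of the segment are wild, and hence the whole segment is. ∎

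**Lemma 5.** *Let $c$ be a $p'$-element of a finite group $D$. There is a $D$-cover, unbranched on $\mathbb G_m$, of type $(1,c)$ at $0$ and of some type $(S,c')$ at $\infty$, with $S$ Sylow in $D$. The elements $c,c'$ are conjugate modulo $O^{p'}(D)$. The cover may be taken to be induced from a connected $D'$-cover with the same types, where $D'$ contains $c$ and $S\langle c'\rangle$.*

*Proof.* Induct on $|D|$. If $p\nmid|D|$, use a Kummer cover.

Otherwise take a Kummer cover with monodromy $c,c^{-1}$ at finite points $b_1,b_2$, induced to $D$. On a small disc where it is trivial, insert a cover induced from $y^p-y=\varepsilon/(x-b_3)$, with $\varepsilon$ small. Apply Lemma 4. The point where the three segments meet is wild, so the germ from it towards $b_1'$ has type $(Q,c_1)$ with $Q\ne1$. Capping gives a cover, unbranched on $\mathbb G_m$, of types $(1,c)$ at $0$ and $(Q,c_1)$ at $\infty$.

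Choose such a cover with $|Q|$ maximal. Apply the inductive hypothesis to $\bar c_1\in N_D(Q)/Q$, and graft our cover into the resulting one at $0$. This replaces $Q$ by a Sylow subgroup of $N_D(Q)$. By maximality, $Q$ is Sylow in $N_D(Q)$, hence in $D$.

The quotient by $O^{p'}(D)$ is a tame cover of $\mathbb G_m$, which gives the conjugacy assertion. For the last assertion, enlarge the inertia at $\infty$ to $S\langle c'\rangle$. Take the component containing the Kummer reduction at $0$, and replace $(S,c')$ by a suitable conjugate. ∎

## 6. Realizing tame inertia

Let $A\ne1$ be a $p$-subgroup whose conjugates generate $G$, and let $c\in N_G(A)$ be a $p'$-element. Start with the $G$-cover of $|x|\ge1$ induced from the Kummer cover of type $(1,c)$. Fill the unit disc by Lemma 3, taking for $\Sigma$ the union of the conjugates of $A$. Enlarge the inertia at $\infty$ to $A\langle c\rangle$.

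If there is no other branch point, $(A,c)$ is realizable. Otherwise apply Lemma 4, changing the coordinate before and after. We obtain a cover $Y(A,c)$ such that:

- it has type $(A,c)$ and inertia group $A\langle c\rangle$ at $\infty$;
- its other inertia groups are conjugate to subgroups of $A$;
- the tree $\Gamma$ spanned by its branch points is wild.

**Proposition 6.** *Let $G$ be quasi-$p$ with Sylow subgroup $S$. Then $(S,c)$ is realizable in $G$ for every $p'$-element $c\in N_G(S)$.*

*Proof.* Induct on $|G|$. If $G$ has a nontrivial normal $p$-subgroup, lift from the quotient by Lemma 2(b). So assume $G\ne1$ and $N_G(Q)\ne G$ for every $p$-subgroup $Q\ne1$.

Let $\mathcal R(S)$ be the union of the cosets $Sc$ with $(S,c)$ realizable. It is a normal subgroup of $N_G(S)$. Indeed, by (F4) there is an $N_G(S)/S$-cover with monodromy $\bar c_1,\bar c_2$ at two finite points and type $(1,\bar c_1\bar c_2)$ at $\infty$. Grafting shows that $\mathcal R(S)$ is closed under products.

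*Step 1.* We extend this definition to normal subgroups $\mathcal R(Q)\trianglelefteq N_G(Q)$ for all $p$-subgroups $Q\ne1$. (A similar family of subgroups occurs in [CT].) They will be compatible with conjugation, contain $O^{p'}(N_G(Q))$, and satisfy:

(i) if $(Q,c)$ is realizable, then $c\in\mathcal R(Q)$;

(ii) if $Q\trianglelefteq Q'$, then $\mathcal R(Q)$ and $\mathcal R(Q')$ have the same intersection with $N_G(Q)\cap N_G(Q')$.

Use downward induction on $|Q|$. Let $Q$ be non-Sylow. Put $H=N_G(Q)$ and $H_0=O^{p'}(H)$, and choose a Sylow subgroup $Q^*\supsetneq Q$ of $H$. Define
$$\mathcal R(Q)=H_0\cdot(\mathcal R(Q^*)\cap H).$$
Since $H=H_0N_H(Q^*)$, this group is normal in $H$ and independent of $Q^*$.

The proposition for the proper subgroup $H_0$, together with (i) for $Q^*$, gives $N_{H_0}(Q^*)\subseteq\mathcal R(Q^*)$. This proves (ii) when $Q'$ is Sylow in $H$.

For the other $Q'\supsetneq Q$, use downward induction on $|Q'|$. Put $H'=N_H(Q')$ and choose a Sylow subgroup $Q''\supsetneq Q'$ of $H'$. Both $\mathcal R(Q)\cap H'$ and $\mathcal R(Q')\cap H'$ contain $O^{p'}(H')$. By the two inductions, both agree with $\mathcal R(Q'')$ on $N_{H'}(Q'')$. Since $H'=O^{p'}(H')N_{H'}(Q'')$, they are equal.

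For (i), graft a cover realizing $(Q,c)$ into the $H/Q$-cover given by Lemma 5. This realizes $(Q^*,c')$ for some $c'\in H$ conjugate to $c$ modulo $H_0$. Then $c'\in\mathcal R(Q^*)\cap H$, so $c\in\mathcal R(Q)$.

*Step 2.* Let $c\in N_G(S)$ be any $p'$-element, and consider $Y(S,c)$. Call a germ $e$ at a point above $\Gamma$ *null* if $D_e\subseteq\mathcal R(W_e)$.

A germ leaving $\Gamma$ points into a disc without branch points. It is null by capping and (i). The germs on edges ending at finite branch points are null, because their stabilizers are $p$-groups.

Let $\eta$ lie above an interior vertex of $\Gamma$. Suppose all germs at $\eta$ are null, except possibly those above the direction of $\infty$. By (ii), their stabilizers lie in $D'=D_\eta\cap\mathcal R(W_\eta)$. This is a normal subgroup of $D_\eta$ of index prime to $p$.

The quotient of the residue curve by $D'$ is thus a connected tame $D_\eta/D'$-cover of a projective line, with at most one branch point. So $D'=D_\eta$. By (ii), the remaining germs at $\eta$ are null too.

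Nullity passes from one end of an edge to the other. Moving up $\Gamma$, we find that the edge ending at $\infty$ is null. Hence $c\in\mathcal R(S)$, as required. ∎

A Sylow subgroup is *TI* if its distinct conjugates intersect trivially.

**Proposition 7.** *Let $L$ be a simple group with a TI Sylow $p$-subgroup $U$. Put $M=N_L(U)$, and let $1\ne A\le U$ be normal in $M$. Then $(A,c)$ is realizable in $L$ for every $p'$-element $c\in M$.*

*Proof.* Consider the $L$-cover $Y(A,c)$. For $\eta$ above $\Gamma$, the group $W_\eta$ lies in a unique Sylow subgroup. This Sylow subgroup is a locally constant, equivariant function of $\eta$. The locus where it equals $U$ is a reduction of the cover to $M$ over $\Gamma$.

By compactness, the reduction extends to a neighbourhood of $\Gamma$. So it extends to an $M$-cover $Z$ of a piece $V$ with $\Gamma\subset V^\circ$.

The inertia groups of $Z$ at finite points lie in $U$ and in conjugates of $A$. By the TI property they lie in $A$. Thus $Z/A$ is unbranched except at $\infty$, where it has type $(1,\bar c)$. Lemma 1(a) gives another lift of $Z/A$, with the same boundary values and branched only at $\infty$. Glue it in place of $Z$. ∎

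## 7. Strongly closed subgroups

Let $S$ be Sylow in $G$. A subgroup $T\le S$ is *strongly closed* if every element of $S$ that is $G$-conjugate to an element of $T$ lies in $T$. We need the following part of the classification by Foote [Fo] for $p=2$ and by Flores and Foote [FF] for odd $p$.

**Classification** ([FF, Theorems 1.1 and 1.2]). *Suppose $T$ is strongly closed and is not Sylow in $\langle T^G\rangle$. Then there are subgroups $H_1\trianglelefteq H\le G$ such that $S\cap H$ is Sylow in $H$, $S\cap H_1\le T$, and $L=H/H_1$ is nonabelian simple. The images $A\le U$ of $T\cap H\le S\cap H$ satisfy $1\ne A\ne U$, the group $A$ is strongly closed in $L$, and one of the following holds.*

1. *$L$ is $U_3(p^n)$, a Suzuki group with $p=2$, or a Ree group ${}^2G_2(3^n)$ with $p=3$.*
2. *$|A|=p$, and $(L,p)$ is $(J_2,3)$, $(HS,5)$, $(McL,5)$, $(Co_2,5)$, $(Co_3,5)$ or $(J_4,11)$.*
3. *$|A|=p=3$ and $L=G_2(q)$, with $3\nmid q$ and $q>2$.*
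4. *$p=3$, $L=J_3$, and $A$ is elementary abelian.*
5. *$p$ is odd, $L$ is of Lie type in characteristic different from $p$, $U$ is homocyclic abelian, and $\Omega_1(U)\le A\le\Phi(U)$.*

**Lemma 8.** *The section $L$ can be chosen so that $U$ is TI.*

*Proof.* Choose it with $|L|$ minimal. Applying the classification to subgroups of $L$ and taking preimages in $H$ gives:

$(*)$ If $X<L$ is proper and $U\cap X$ is Sylow in $X$, then $A\cap X$ is Sylow in its normal closure in $X$.

In particular, no proper simple subgroup of $L$ contains both a nonidentity element conjugate into $A$ and a $p$-element not conjugate into $A$. We go through the list, using [At] for the sporadic groups.

In case 1, $U$ is TI. In case 2, $L$ has a proper subgroup $U_3(p)$ containing a Sylow $p$-subgroup of $L$. This contradicts $(*)$.

In case 3, $L$ contains $G_2(2)'\cong U_3(3)$; for odd $q$ see [Kl]. There are two classes of elements of order 3 in $L$, with centralizers $\mathrm{SL}_3^\epsilon(q)$ and $\mathrm{GL}_2^\epsilon(q)$, where $q\equiv\epsilon\pmod3$. The second centralizer has abelian Sylow 3-subgroups. So both $A$ and the centre of a Sylow subgroup $3^{1+2}$ of $U_3(3)$ are generated by elements of the first class. Since $|A|<27$, this contradicts $(*)$.

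In case 4, the subgroup $\mathrm{PSL}_2(17)$ contains an element of order 9, which is not conjugate into $A$. Its cube lies in the unique 3-central class $3B$ of $J_3$, and this class meets $A$. Again $(*)$ is contradicted.

In case 5, let $z\in U$ have order $p$. Every Sylow subgroup containing $z$ lies in $X=C_L(z)$, so it suffices to show that $U\trianglelefteq X$. Put $X_0=\langle A^X\rangle$. It contains every element of order $p$ in $X$, and by $(*)$ we have $X_0\cap U=A\le\Phi(U)$. Tate's theorem [Ta] says that a normal subgroup meeting a Sylow $p$-subgroup inside its Frattini subgroup is $p$-nilpotent. So $X_0$ is $p$-nilpotent.

Since $U$ is abelian but not elementary abelian, the structure of Sylow subgroups in groups of Lie type [GLS, §4.10] gives two facts.

- We have $L=\mathbf G^F/Z(\mathbf G^F)$, with $\mathbf G$ simply connected and $p\nmid|Z(\mathbf G^F)|$. (If $p$ divides the order of the centre, an abelian Sylow subgroup occurs only for $\mathrm{PSL}_3^\epsilon(q)$ with $p=3$, and it is elementary.)
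- If $p=3$, then $L$ is not defined over $\mathbb F_2$.

Regard $U$ as a subgroup of $\mathbf G^F$. The centralizer $\mathbf H=C_{\mathbf G}(z)$ is connected reductive, and $X$ is the image of $\mathbf H^F$. We have
$$|\mathbf H^F|=|Z^\circ(\mathbf H)^F|\prod_j|X_j|,$$
where the $X_j$ are the universal groups of Lie type attached to $[\mathbf H,\mathbf H]$. If no $|X_j|$ is divisible by $p$, then $U$ is central in $X$ and we are done.

Suppose $p$ divides $|X_j|$. The solvable possibilities are excluded: $\mathrm{SL}_2(2)$ and $\mathrm{SU}_3(2)$ by the second fact, $\mathrm{SL}_2(3)$ because $p$ is odd and is not the characteristic, and ${}^2B_2(2)$ because it occurs only for $\mathbf G^F={}^2B_2(2)$ or ${}^2F_4(2)$.

So the image of $[X_j,X_j]$ in $X$ is quasisimple of order divisible by $p$. Its Sylow $p$-subgroups are abelian, so its centre has order prime to $p$. It is therefore generated by elements of order $p$, and it lies in the $p$-nilpotent group $X_0$. This is impossible. ∎

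**Proposition 9.** *Suppose $T<S$ is a proper strongly closed subgroup and $\langle T^G\rangle=G$. Then there are $T_1\le T$, a subgroup $J$ with $T_1\trianglelefteq J\le G$, and an element $u\in(S\cap J)\setminus T$, such that $J$ is generated by $T_1$ and elements $c$ for which $(T_1,c)$ is realizable in $G$.*

*Proof.* Take $H,H_1,L,A,U$ from Lemma 8. Put $T_1=T\cap H$ and $S_0=S\cap H_1\le T_1$. By the Frattini argument we may replace $H$ and $H_1$ by the normalizers of $S_0$ in them. So assume $S_0\trianglelefteq H$.

Let $J$ be generated by $T_1$ and all $c\in N_H(T_1)$ with $(T_1,c)$ realizable in $G$. Then $J\trianglelefteq N_H(T_1)$.

Let $\bar c$ be a $p'$-element of $M=N_L(U)$. By Proposition 7 and Lemma 2(c), some homomorphism $\pi_1(\mathbb A^1)\to L$ has inertia group $A\langle\bar c\rangle$. Lift it to $H$ by (F4). The lift has some type $(Q,c)$, with inertia group $Q\langle c\rangle$ mapping onto $A\langle\bar c\rangle$.

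Both $QS_0$ and $T_1$ are Sylow subgroups of $H_1T_1$. After conjugating by an element of $H_1$, they are equal. Then $(T_1,c)$ is realizable, and the image of $J$ in $L$ contains $\bar c$.

Since $U$ is TI, $M$ controls fusion in $U$. The focal subgroup theorem gives $U\cap[M,M]=U\cap[L,L]=U$. Hence $M$ is generated by its $p'$-elements, and the image of $J$ contains $M$. So $p$ divides $|J:T_1|$.

Finally, $S\cap H$ is Sylow in $N_H(T_1)$, so $S\cap J$ is Sylow in $J$. Choose $u\in(S\cap J)\setminus T_1$. Then $u\notin T$, since $T\cap H=T_1$. ∎

## 8. Proof of the theorem

Choose the coordinate so that all $x_i$ are finite. Fix a Sylow subgroup $S$ of $G$ and put $N=N_G(S)$. We may replace each $I_i$ by a conjugate.

### 8.1. A tree of groups

We define a finite tree with subgroups $D_v,D_e\le G$ attached to its vertices and edges. It has a central vertex $o$, with $D_o=N$, and two kinds of arms.

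**An inertia arm for each $i$.** Put $(Q_0,\gamma_0)=(P_i,c_i)$. Given $(Q_j,\gamma_j)$, apply Lemma 5 to $N_G(Q_j)/Q_j$. We obtain:

- a subgroup $D_j$ with $Q_j\langle\gamma_j\rangle\le D_j\le N_G(Q_j)$;
- a pair $(Q_{j+1},\gamma_{j+1})$ in $D_j$, with $Q_{j+1}$ Sylow in $N_G(Q_j)$;
- a connected $D_j/Q_j$-cover $X_j$, unbranched on $\mathbb G_m$, of types $(1,\bar\gamma_j)$ at $0$ and $(Q_{j+1}/Q_j,\bar\gamma_{j+1})$ at $\infty$.

Stop at some $n\ge1$ with $Q_n$ Sylow in $G$. Conjugate the whole construction so that $Q_n=S$. The arm has vertex groups $D_0,\dots,D_{n-1},D_n=N$, the last vertex being $o$. The edge between $D_j$ and $D_{j+1}$ has group $Q_{j+1}\langle\gamma_{j+1}\rangle$.

**A fusion arm for each $E\le S$ with $N_S(E)$ Sylow in $N_G(E)$.** Put $D_E=O^{p'}(N_G(E))$, $S_1=N_S(E)$ and $S_{j+1}=N_S(S_j)$, stopping when $S_l=S$. Put $S_{l+1}=N$. The arm has vertex groups $D_E,S_1,\dots,S_l,S_{l+1}$, the last vertex being $o$. Its edge groups are $S_1,S_1,S_2,\dots,S_l$.

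### 8.2. Models

A *model* consists of a $G$-cover $Y$ of $\mathbb P^1$, pairwise disjoint pieces $V_v$, pairwise disjoint closed annuli $V_e$, and reductions $Z_v,Z_e$ of $Y$ over them to $D_v,D_e$. We require the following.

**(M1)** If $v$ is an end of $e$, then $V_v\cap V_e$ is a common boundary circle, over which $Z_e\subseteq Z_v$. Otherwise $V_v\cap V_e=\emptyset$.

**(M2)** Each $Z_v$ is connected over $V_v^\circ$.

**(M3)** $Y$ is connected over some closed disc disjoint from all $V_v$ and $V_e$.

**(M4)** The point $x_i$ lies in the interior of the piece at the outer end of its inertia arm. The reduction there has type $(P_i,c_i)$ at $x_i$.

**(M5)** All branch points lie in the interiors of the $V_v$ and $V_e$.

Branch points other than the $x_i$ are called *extra*.

**Lemma 10.** *There is a model whose only possible extra branch point is $\infty\in V_o^\circ$, with inertia in $S$.*

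*Proof.* We build each arm by Lemma 2(b). For an inertia arm, lift $X_0$ to $D_0$, graft the result into $X_1$ at $0$, and continue up to $X_{n-1}$. For a fusion arm, start from a connected $D_E/E$-cover of type $(S_1/E,1)$ given by (F5), and lift it to $D_E$. Then graft successively into trivial covers, with $D=Q=S_j$ for $j=1,\dots,l$.

By (F4), choose a connected $N/S$-cover that is unbranched at $\infty$ and has at each $x_i$ the monodromy $\bar\gamma_n$ of the corresponding arm. It may have further branch points. Graft into it:

- the inertia arms, at the $x_i$;
- covers given by Proposition 6, at its other branch points;
- the fusion arms and a connected $G$-cover from (F5), at unbranched points.

Each time we graft along an edge $e$, the inserted cover has a reduction to $D_e$ near $\infty$. Take for $V_e$ a large annulus $r'\le|x|\le r$ on which this reduction exists. Cut off the preceding piece at radius $r'$, and graft the disc of radius $r$. Conditions (M1)–(M5) hold when the radii are large enough. ∎

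Call a $p$-subgroup $A\le D_v$ *removable at $v$* if the following holds. Given any model and an extra branch point $b\in V_v^\circ$ at which an inertia group of $Z_v$ lies in $A$, there is a model whose extra branch points are the old ones other than $b$. Each of these must still belong to the same vertex or edge and have the same inertia groups in the corresponding reduction.

Subgroups of removable groups are removable. Our goal is to show that $S$ is removable at $o$.

**Lemma 11.** *Let $e$ join $v$ and $w$, and let $R\le D_e$. Suppose $A_v=\langle R^{D_v}\rangle$ and $A_w=\langle R^{D_w}\rangle$ are $p$-subgroups of $D_e$, and $R\trianglelefteq A_w$. If $A_v$ is removable at $v$, then $A_w$ is removable at $w$.*

*Proof.* Let $b\in V_w^\circ$ be an extra branch point with inertia in $A_w$. Glue $Z_w$ to the $D_w$-cover induced from $Z_e$. This gives a $D_w$-cover $Z$ of the piece $V_w\cup V_e$, connected over its interior. The quotient $Z/A_w$ is unbranched at $b$.

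Choose an unbranched point $b'\in V_e^\circ$ and a point $\bar z\in Z_e/A_w$ above it. Apply Lemma 1(b),(c) to $Z/A_w$, with free point $b'$ and $W=V_w^\circ$. Prescribe the trivial lift at $b$, and the old lifts on the boundary and at the other branch points. Take the new $Z_e$ to be the preimage of $Z_e/A_w$. We get a model in which $b$ is replaced by $b'$, where an inertia group of $Z_e$ lies in $R$.

Now apply Lemma 1(a),(c) in the same way on $V_v\cup V_e$, with kernel $A_v$. This replaces $b'$ by a point of $V_v^\circ$ with inertia in $A_v$. That point can be removed by hypothesis. ∎

### 8.3. The group $S$ is removable

Let $T$ be the set of $u\in S$ such that $\langle u\rangle$ is removable at $o$. It is invariant under conjugation by $N$.

**Step 1: $T$ is a normal subgroup of $N$ and is removable at $o$.**

Let $b\in V_o^\circ$ be an extra branch point with inertia in $\langle T\rangle$. On a small closed disc around $b$, the cover $Z_o$ has a reduction to $\langle T\rangle$. Refill this disc by Lemma 3, with $\Sigma=T$. By (F2), condition (M2) is preserved. Each new branch point has inertia in $\langle u\rangle$ for some $u\in T$, so we can remove them one at a time. Thus $\langle T\rangle$ is removable, and $T=\langle T\rangle$.

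**Step 2: $P_i\le T$ for all $i$.**

Consider the $i$-th inertia arm. The group $A_0=P_i$ is removable at its outer end. Indeed, apply Lemma 1(a),(c) with kernel $P_i$ and free point $x_i$. The quotient by $P_i$ is unchanged, so (M4) is preserved.

Define $A_{j+1}=\langle A_j^{D_{j+1}}\rangle$. Inductively $A_j\le Q_j$, because $Q_j\le Q_{j+1}\trianglelefteq D_{j+1}$. Also $A_j\trianglelefteq A_{j+1}$, because $A_j\trianglelefteq D_j$ and $A_{j+1}\le Q_{j+1}\le D_j$. So Lemma 11, with $R=A_j$, applies along each edge. Hence $A_n\supseteq P_i$ is removable at $o$.

**Step 3: $T$ is strongly closed.**

Consider the fusion arm of $E$. The group $T\cap S_j$ is normal in both $S_j$ and $S_{j+1}$. Applying Lemma 11 outward from $o$, we see that $T\cap S_j$ is removable at the vertex $S_j$.

Next take $R=T\cap E$, which is normal in $S_1$. Its normal closure $B_0$ in $D_E$ lies in $E$, so $R\trianglelefteq B_0$. By Lemma 11, $B_0$ is removable at the vertex $D_E$.

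Now return along the arm, putting $B_j=\langle B_{j-1}^{S_j}\rangle$. We have $B_1=B_0$. For $j\ge2$ we have $B_{j-1}\trianglelefteq S_{j-1}\trianglelefteq S_j$, so $B_{j-1}\trianglelefteq B_j\le S_{j-1}$. By Lemma 11, $B_{l+1}$ is removable at $o$. Therefore $B_0\le T$. In other words, $T\cap E$ is normalized by $O^{p'}(N_G(E))$.

Alperin's fusion theorem [Al] states that any $G$-conjugation between elements of $S$ is a composite of conjugations by elements of $N$ and by $p$-elements of groups $N_G(E)$. Here $E\le S$ contains the element being conjugated, and $N_S(E)$ is Sylow in $N_G(E)$. Each such step preserves membership in $T$. So $T$ is strongly closed.

**Step 4: $T=S$.**

Suppose not. By Step 2, $\langle T^G\rangle=G$. Take $T_1,J,u$ from Proposition 9. We show that $\langle u\rangle$ is removable at $o$, which contradicts $u\notin T$.

Let $b\in V_o^\circ$ be an extra branch point with inertia in $\langle u\rangle$. Choose small concentric closed discs $\Delta'\subsetneq\Delta$ around $b$, such that $Z_o$ has a reduction to $\langle u\rangle$ over $\Delta$. Induce this reduction to $J$ and divide by $T_1$.

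By Lemma 3, we can change this $J/T_1$-cover inside $\Delta'$ so that every branch point has type $(1,\bar c)$ with $(T_1,c)$ realizable in $G$. Here we use that the set of such $c$ is stable under powers and under conjugation by $J$.

As in Lemma 2(b), cut small holes around these branch points and fill them with rescaled copies of covers realizing the pairs $(T_1,c)$. These fillings are unbranched. On the rest of $\Delta$, Lemma 1(a) gives a lift to $J$ that matches the fillings and the original torsor on $\partial\Delta$. We can place its only possible branch point $b'$ in the open annulus between $\partial\Delta'$ and $\partial\Delta$. The inertia at $b'$ lies in $T_1$.

Over the closed annulus the $J/T_1$-cover was not changed. So the new cover has a reduction there to $T_1\langle u\rangle\le S$, compatible with $Z_o$ on $\partial\Delta$. Delete the open disc bounded by $\partial\Delta'$ from $V_o$. By (F2) we again have a model, in which $b$ is replaced by $b'$. Since $T_1\le T$, the point $b'$ can be removed. This is the desired contradiction.

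### 8.4. Conclusion

The group $S$ is removable at $o$. So we can remove the extra branch point from the model of Lemma 10. The resulting $G$-cover is connected by (M3), is unbranched outside $x_1,\dots,x_r$, and has type $(P_i,c_i)$ at $x_i$. By Lemma 2(c) we may make its inertia group at $x_i$ equal to $I_i$. Specializing to $k$ by (F3) proves the theorem. ∎
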